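\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{assumption}[theo]{Assumption}
\newtheorem{defi}[theo]{Definition}

\title{Huygens' principle despite unequal diffusivities\\ in the thermo-diffusive system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spreading of flames in the thermo-diffusive system, for reaction rates that are degenerate at the cold state: ignition kinetics, Arrhenius kinetics, and autocatalysis of any order larger than one. The speed is then not given by a linearization, and there is no comparison principle unless the Lewis number equals one. We prove that, for all Lewis numbers in an interval around one and in every dimension, the flame spreads exactly at the speed $c_L$ of the planar wave. More precisely, the burnt region at time $t$ is, up to $o(t)$, the $c_Lt$-neighbourhood of the set that was ignited. This set is arbitrary, so that fronts may collide and enclose pockets. The initial data need not be close to a wave, and may have algebraic tails down to the critical exponent.
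\end{abstract}

\section{Introduction}

This paper deals with the \emph{speed of propagation} of the solutions of the thermo-diffusive system
\begin{equation}\label{eq}
\partial_tT=L\Delta T+Yf(T),\qquad \partial_tY=\Delta Y-Yf(T),\qquad t>0,\ x\in\R^N.
\end{equation}
In combustion, $T$ is the temperature, $Y$ the mass fraction of the fuel and $L>0$ the Lewis number. For $f(T)=T^m$, the system also describes the autocatalytic reaction $A+mB\to(m+1)B$. One expects a flame to advance, on large scales, along its normal with the speed of the planar wave. This is \emph{Huygens' principle}, on which the $G$-equation of combustion theory rests. Our aim is to prove it when $f'(0)=0$ and $L$ is fixed, close to $1$ but different from $1$.

\medskip

\noindent{\bf The equidiffusive case.} If $L=1$ and $T+Y\equiv1$ initially, then \eqref{eq} reduces to
\begin{equation}\label{scalar}
\partial_tV=\Delta V+F_1(V),\qquad F_1(V):=(1-V)f(V).
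\end{equation}
Aronson and Weinberger \cite{AW} proved that large enough compactly supported data spread at the minimal speed of traveling waves. We refer to \cite{BBS} for Huygens' principle in scalar bistable equations, and to \cite{HRo} for general unbounded initial supports. These works rely on the comparison principle. For gradient systems, it can be replaced by an energy with exponential weight \cite{FM,GR,OR}.

\medskip

\noindent{\bf Unequal diffusivities.} Neither tool is available when $L\neq1$. Planar waves were constructed in \cite{BNS,Mar,BN}. For the Cauchy problem, even a uniform bound on $T$ is delicate, see \cite{CX,LRR,Wang}. For rates of the KPP type, the speed is given by the linearization at the cold state \cite{HRy}, and Chen and Qi \cite{CQ} located the front when $f(T)=T$ and $N=1$.

When $f'(0)=0$, the speed is determined by the whole nonlinear profile. To our knowledge, it was then identified only for small perturbations of a planar wave. For such stability results, in this and related systems, see \cite{FG,Kap,GLY} and, for perturbations that are not localized, de Rijk and van Winden \cite{dRvW}. The exact spreading speed of a spark does not seem to have been known for $L\ne1$, even on the line. Comparison with scalar equations only traps it in an interval which shrinks as $L\to1$, and so leaves an error on the position that grows linearly in time.

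We remove this error, for ignited sets of any shape. The main step is a Liouville type theorem for entire solutions. Its proof starts from two integral identities, which give the exact speed for a scalar equation. For the system they contain an error term, which is linear in the distance to the planar wave, whereas the dissipation is only quadratic. We show that the \emph{average} of this error along the front is quadratic, with a small constant.

Some restriction on $L$ is to be expected. Indeed, planar flames can lose their stability and become cellular for small $L$, or oscillate for large $L$ \cite{Siv,GlR,BLZ}.

\section{Assumptions and main results}\label{s:results}

The following is assumed throughout.

\begin{assumption}[Degenerate reaction rate]\label{ass:f}
The function $f$ belongs to $C^1([0,\infty))\cap C^2((0,\infty))$, and $f(0)=f'(0)=0$. There is $\theta\in[0,1)$ such that $f=0$ on $[0,\theta]$ and $f>0$ on $(\theta,\infty)$. There is $m>1$ such that $f''(T)=O(T^{m-2})$ as $T\to0$.
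\end{assumption}

This covers $f(T)=T^m$. It also covers ignition rates and the Arrhenius rate $e^{-E/T}$, for which any $m$ is admissible. No monotonicity or growth condition is required.

We use the following classical facts on \eqref{scalar}, see \cite{AW}. There are $c_1>0$ and a decreasing solution of $\phi''+c_1\phi'+F_1(\phi)=0$ with $\phi(-\infty)=1$, $\phi(+\infty)=0$ and $(\phi'/\phi)(+\infty)=-c_1$. The speed $c_1$ is the only wave speed if $\theta>0$, and the minimal one if $\theta=0$. Call a pair $(\vartheta,r)\in(0,1]\times(0,\infty)$ \emph{igniting} if the solution $V$ starting from $\vartheta\mathbf 1_{B_r}$ tends to $1$ locally uniformly. In this case
\begin{equation}\label{AW}
\lim_{t\to\infty}\ \inf_{|x|\le\nu t}V(t,x)=1,\qquad\forall\,0<\nu<c_1.
\end{equation}
If $\vartheta>\theta$, the pair is igniting for large $r$. If $f(T)=T^m$ with $m\le1+2/N$, every pair is igniting.

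For $L$ close to $1$, the wave $\phi$ persists as a planar wave of \eqref{eq} with exponential tails (Proposition \ref{prop:wave}). We denote its speed by $c_L$.

\begin{assumption}[Initial condition]\label{ass:data}
An igniting pair $(\vartheta,r)$ and constants $M\ge1$, $\gamma>\frac1{m-1}$ are given. The data $T_0,Y_0$ are measurable, with $0\le Y_0\le1\le T_0+Y_0$. There is a nonempty closed set $\Omega\subset\R^N$ such that, with $d(x):=\operatorname{dist}(x,\Omega)$,
$$
\vartheta\,\mathbf 1_{\{d<r\}}\le T_0\le M(1+d)^{-\gamma}.
$$
\end{assumption}

Our main result says that the burnt region grows from $\Omega$ at the speed $c_L$.

\begin{theo}[Huygens' principle]\label{th:main}
There is $\ep_0>0$, depending only on $N,f,\vartheta,r,M,\gamma$, such that the following holds if $|L-1|\le\ep_0$. Under Assumption \ref{ass:data}, the solution of \eqref{eq} is global, $T\le M+2$, and for any $\eta\in(0,c_L)$,
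\begin{gather}
\lim_{t\to\infty}\ \sup_{d(x)\ge(c_L+\eta)t}\big(T+1-Y\big)(t,x)=0,\label{ahead}\\
\lim_{t\to\infty}\ \sup_{d(x)\le(c_L-\eta)t}\Big(Y+\big|T-e^{Lt\Delta}(T_0+Y_0)\big|\Big)(t,x)=0.\label{behind}
\end{gather}
The limits are uniform with respect to $\Omega$ and to the data.
\end{theo}

The threshold $\frac1{m-1}$ on the tail cannot be lowered: for $N=L=1$ and $f(T)=T^m$, Alfaro \cite{Alf} proved that tails $x^{-\gamma}$ with $\gamma<\frac1{m-1}$ make the front accelerate. Our constant $\ep_0$ is not explicit.

Taking $\Omega=\{0\}$, we obtain the theorem of Aronson and Weinberger for the system.

\begin{cor}[Spreading of a spark]
Let $Y_0\equiv1$, and let $T_0\ge\vartheta\mathbf 1_{B_r}$ be bounded with compact support, where $(\vartheta,r)$ is igniting. If $|L-1|$ is small enough then, for any $\eta\in(0,c_L)$, $(T,Y)$ tends to $(1,0)$ uniformly in $\{|x|\le(c_L-\eta)t\}$, and to $(0,1)$ uniformly in $\{|x|\ge(c_L+\eta)t\}$.
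\end{cor}

The uniformity in $\Omega$ gives the thin flame limit, for all times and through all singularities.

\begin{cor}[Convergence to the $G$-equation]
Let $|L-1|\le\ep_0$ and let $\Gamma\neq\emptyset$ be closed. Let $(T_n,Y_n)$ be solutions whose data satisfy Assumption \ref{ass:data} with $\Omega=n\Gamma$. Then, locally uniformly, $Y_n(nt,nx)\to0$ in $\{\operatorname{dist}(x,\Gamma)<c_Lt\}$ and $Y_n(nt,nx)\to1$ in $\{\operatorname{dist}(x,\Gamma)>c_Lt>0\}$.
\end{cor}

Theorem \ref{th:main} is deduced from a result on entire solutions. The class below is a quantitative version of the transition fronts of \cite{BH}.

\begin{defi}[Flames]\label{def:flame}
Let $K\ge2$. A $K$-flame is a classical solution of \eqref{eq} on $\R\times\R^N$, with $0\le Y\le1$ and $0\le T\le K$, together with a function $\sigma:\R^N\to\R$ whose Lipschitz constant is at most $1/(0.99\,c_1)$, such that, with $b:=0.9\,c_1^2$,
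$$
T+1-Y\le Ke^{b(t-\sigma(x))},\qquad Y\le Ke^{-(t-\sigma(x))/K},\qquad f(T)\ge\tfrac1K\ \text{ if }t\ge\sigma(x)+K.
$$
\end{defi}

Thus $\sigma(x)$ is the time at which the flame reaches $x$. No flatness of the front is assumed.

\begin{theo}[The speed of entire flames]\label{th:liouville}
For any $K\geq 2$ there is $\ep_K>0$ such that, if $|L-1|\le\ep_K$, the following holds for any $K$-flame and any $\xi\in\R^N$.
\begin{itemize}
\item[(i)] If $\sigma(x)-\xi\cdot x$ is bounded from below, then $|\xi|\ge1/c_L$.
\item[(ii)] If $\sigma(x)-\xi\cdot x$ is bounded from above, then $|\xi|\le1/c_L$.
\end{itemize}
\end{theo}

In particular, a $K$-flame that stays at bounded distance from a uniformly moving plane has mean speed $c_L$, however wrinkled or unsteady it is.

\medskip

Section \ref{s:planar} contains preliminaries on planar flames and on the enthalpy. Theorem \ref{th:liouville} is proved in Section \ref{s:liouville}. In Section \ref{s:width} we show that solutions of the Cauchy problem have bounded width, so that their limits along the front are $K$-flames. Theorem \ref{th:main} follows in Section \ref{s:huygens}.

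\section{Planar flames and the enthalpy}\label{s:planar}

We set $\ep:=|L-1|$ and $\alpha:=\min(1,m-1)$, and we extend $f$ by $0$ to $(-\infty,0)$. We work with $u:=1-Y$ and the excess enthalpy $W:=T-u$, which solve
\begin{equation}\label{uW}
\partial_tu-\Delta u=(1-u)f(T),\qquad\partial_tW-L\Delta W=(L-1)\Delta u.
\end{equation}
The number $\ep$ is always small. The letters $C,\kappa$ denote positive constants independent of $L$, and $A\asymp B$ means $\kappa B\le A\le CB$. In Sections \ref{s:planar} and \ref{s:liouville}, these constants depend only on $N,f,K$, and $o(1)$ denotes a quantity depending only on $N,f,K,L$ which tends to $0$ with $\ep$.

A planar wave $(u,T)=(U,\Theta)(t-x\cdot e/c)$, $|e|=1$, is a solution of
\begin{equation}\label{wave}
U'-c^{-2}U''=\Theta'-Lc^{-2}\Theta''=(1-U)f(\Theta)
\end{equation}
joining $(0,0)$ at $-\infty$ to $(1,1)$ at $+\infty$. We fix a smooth nondecreasing function $\Sigma$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, and we normalize waves by $\int_\R(\mathbf 1_{s>0}-\Sigma(U(s)))\,ds=0$.

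\begin{prop}[Planar flames]\label{prop:wave}
For small $\ep$ there is a planar wave with speed $c=c_L$, such that $U'>0$ and $\Theta>0$. As $L\to1$, $c_L\to c_1$, and $U$ and $\Theta$ converge in $C^2_{loc}$ to the profile of the scalar wave. Moreover $U''<0$ for $s\ge C$, and
\begin{align*}
&U\asymp U'\asymp e^{c^2s},\quad\Theta\asymp e^{c^2s/L},\quad|U''|\le CU,\quad|\Theta'|+|\Theta''|\le C\Theta&&\text{for }s\le0,\\
&U'\asymp1-U,\quad|1-\Theta|+|\Theta'|+|\Theta''|+|U''|\le C(1-U)&&\text{for }s\ge0.
\end{align*}
\end{prop}

\begin{proof}
We look for an orbit from $O=(0,0,0)$ to $P=(1,1,1)$ of the $C^1$ system
$$
U'=c^2(U-J),\qquad\Theta'=\frac{c^2}L(\Theta-J),\qquad J'=(1-U)f(\Theta).
$$
At $O$ the eigenvalues are $c^2$, $c^2/L$, $0$, and the local unstable manifold is a graph $J=\mathcal J(U,\Theta)$. At $P$ exactly one eigenvalue $-\nu$ is negative, and the local stable manifold is a graph over $U$. Both manifolds depend continuously on $(c,L)$.

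For $L=1$, the stable manifold of $P$ lies in the invariant plane $\{\Theta=U\}$. In this plane, writing $U'=cp(U)$ gives $p'=c-F_1/p$. The branch issuing from $O$ satisfies $p\sim cU$. Hence it is strictly increasing in $c$, as this equation prevents a first crossing of two such branches. In the same way, the branch entering $P$ is strictly decreasing in $c$. The two branches coincide for $c=c_1$. Now evaluate $J-\mathcal J(U,\Theta)$ where the stable manifold of $P$ crosses a fixed small level of $U$. This quantity is continuous near $(c,L)=(c_1,1)$, and for $L=1$ it changes sign at $c_1$. It therefore vanishes at some $c_L\to c_1$. This gives the wave and the convergence.

On the unstable manifold of $O$, the orbit decays as $s\to-\infty$ with a rate as close to $c_1^2$ as we wish, uniformly for small $\ep$. Hence $0\le J\le Ce^{(1+\alpha/2)c_1^2s}$ for $s\le0$. It follows that $e^{-c^2s}U$ and $e^{-c^2s/L}\Theta$ are nonincreasing and bounded on $(-\infty,0]$, and that $J/U\to0$ uniformly at $-\infty$. This gives the bounds near $-\infty$. On the stable manifold of $P$, $1-\Theta$ and $1-J$ are $O(1-U)$, while $U'/(1-U)\to\nu$ and $U''/U'\to-\nu$ uniformly. This gives the bounds near $+\infty$. On bounded intervals we use the convergence.
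\end{proof}

From now on $c=c_L$. We define $W^*:=\Theta-U$, and two functions $p,F$ on $[0,1]$ by
$$
U'=c\,p(U),\qquad F(U)=(1-U)f(\Theta).
$$
By \eqref{wave} and Proposition \ref{prop:wave},
\begin{equation}\label{p}
F=p\,(c-p'),\qquad p(u)\asymp u(1-u),\qquad0\le c-p'(u)\le Cu^{\alpha/2},\qquad p'<0\text{ on }[1-\kappa,1].
\end{equation}
Thus $U$ is an exact wave of the scalar equation with reaction $F$. The next lemma compares this reaction with the true one.

\begin{lem}[Expansion around the wave]\label{lem:taylor}
For $0\le u\le1$, $0\le T\le K$ and $s\in\R$, let
$$
v:=u-U(s),\qquad w:=T-u-W^*(s),\qquad E:=(1-u)f(T)-F(u).
$$
There are $\kappa_0>0$ and functions of $s$ with $|E_v|\le o(1)e^{-\kappa_0|s|}$, $|E_w|\le Ce^{-\kappa_0|s|}$, such that
\begin{gather}
|E|\le o(1)|v|+C|w|,\label{Ta}\\
U'\,|E-E_vv-E_ww|\le o(1)v^2+C|w|(|v|+|w|),\label{Tb}\\
U\,\big|(1-u)f(T)-F(U)-(F'(U)+E_v)v-E_ww\big|\le C(v^2+w^2).\label{Tc}
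\end{gather}
\end{lem}

\begin{proof}
Let $\Phi:=F-F_1$, so that $\Phi(U)=(1-U)(f(\Theta)-f(U))$. The first two derivatives of this expression in $s$ are $O(U^{1+\alpha/2}(1-U)^2)$, and they tend to $0$ locally uniformly with $\ep$. Hence
\begin{equation}\label{Phi}
|\Phi'|+p\,|\Phi''|\le o(1)\quad\text{on }(0,1).
\end{equation}
We have $E=\mathcal E(u,W^*+w)$, where $\mathcal E(u,W):=(1-u)(f(u+W)-f(u))-\Phi(u)$, and $\mathcal E(U,W^*)=0$. Since $|W^*|\le o(1)$, we have $|\partial_u\mathcal E(\cdot,W^*)|\le o(1)$, and \eqref{Ta} follows. Let $E_v,E_w$ be the partial derivatives of $\mathcal E$ at $(U,W^*)$. Then $E_w=(1-U)f'(\Theta)$ and $E_v=-E_w(W^*)'/U'$. Both are $O(e^{-2\kappa_0|s|})$ for some $\kappa_0>0$, and $E_v\to0$ locally uniformly. This gives their bounds.

The quotient $\mathfrak d(X,h):=(f'(X+h)-f'(X))/h$ is continuous on $(0,\infty)\times\R$. Distinguishing $|h|\le X/2$ from $|h|>X/2$, we see that $|\mathfrak d(X,h)|\le CX^{\alpha-1}$ for bounded $X,h$. Since $\Theta^{\alpha-1}+U^{\alpha-1}\le CU^{\alpha/2-1}$, Taylor's formula gives \eqref{Tc}, and also
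$$
U'\,|\mathcal E(u,W^*+w)-\mathcal E(u,W^*)-E_ww|\le C|w|(|v|+|w|).
$$
It remains to bound the first order Taylor remainder of $\mathcal E(\cdot,W^*)$ at $U$. That of $\Phi$ is at most $o(1)v^2/p(U)$ by \eqref{Phi}: use $\Phi''$ if $|v|\le\frac12\min(U,1-U)$, and $\Phi'$ otherwise. That of the other term is at most
$$
v^2\Big(|f'(\Theta)-f'(U)|+\sup_{|h|\le1}|\mathfrak d(\Theta,h)-\mathfrak d(U,h)|\Big).
$$
Once multiplied by $U'$, the bracket is $O(U^{\alpha/2}(1-U))$ and tends to $0$ locally uniformly, hence uniformly. This proves \eqref{Tb}.
\end{proof}

The enthalpy is a singular integral of $u$, see \cite{LRR}, and need not be small. Its derivatives are.

\begin{lem}[Slow variation of the enthalpy]\label{lem:W}
Let $(u,W)$ solve \eqref{uW} for $t>0$, with $0\le u\le1$, $|W_0|\le C$ and $f(T)+|f'(T)|\le C$. Then $|W-e^{Lt\Delta}W_0|\le C\ep(1+\sqrt t)$ and, for $t\ge2$,
$$
\|u(t)\|_{C^{2,1/2}}\le C,\qquad|\nabla W|+|\partial_tW|\le C(\ep+t^{-1/2}).
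$$
\end{lem}

\begin{proof}
We have
\begin{equation}\label{Z}
W=e^{Lt\Delta}W_0+(L-1)Z,\qquad Z(t):=\int_0^t\Delta e^{L(t-t')\Delta}u(t')\,dt'.
\end{equation}
The reaction is bounded, so $|\nabla u|\le C(1+t^{-1/2})$ and thus $|Z|\le C(1+\sqrt t)$. Next,
$$
\|\nabla^j\Delta e^{Lt\Delta}\varphi\|_\infty\le C\min\big(t^{-1-j/2}\|\varphi\|_\infty,\ t^{-3/4}\|\varphi\|_{C^{j,1/2}}\big),\qquad j=1,2.
$$
As $u(t)$ is bounded in $C^{1,1/2}$ for $t\ge\frac12$, $\nabla Z$ is bounded for $t\ge1$. So are $\nabla T$ and the gradient of the reaction. Hence $u(t)$ is bounded in $C^{2,1/2}$ for $t\ge\frac32$, and $\nabla^2Z$ is bounded for $t\ge2$. The bound on $\partial_tW$ follows from \eqref{uW}.
\end{proof}

\section{The speed of entire flames}\label{s:liouville}

This section is devoted to Theorem \ref{th:liouville}. We argue by contradiction, and fix a $K$-flame, a unit vector $e$ and $\eta>0$ such that
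\begin{itemize}
\item[(i)] either $\xi=(\frac1c-\eta)e$, $\eta\le\frac1c$, and $\sigma-\xi\cdot x$ is bounded from below,
\item[(ii)] or $\xi=(\frac1c+\eta)e$ and $\sigma-\xi\cdot x$ is bounded from above.
\end{itemize}
In the second case $\eta\le C$, since $\sigma$ is Lipschitz.

Let us first describe the argument. The function $u$ solves
\begin{equation}\label{uE}
\partial_tu-\Delta u-F(u)=E,
\end{equation}
with $E$ as in Lemma \ref{lem:taylor}. If $\mathcal N$ denotes the mean square distance to the planar wave, a suitable multiplier bounds $\mathcal N^2+\eta$ by an integral of $E$. The Cauchy--Schwarz inequality bounds this integral by $o(1)\mathcal N$, which only shows that $\eta$ is small. We shall bound it by $o(1)(\mathcal N^2+\eta)$, which is incompatible with $\eta>0$.

\subsection{Defects and weights}

We define a smooth arrival time, and the time elapsed since the arrival, by
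$$
\tau(x):=\int_\R\big(\mathbf 1_{t>0}-\Sigma(u(t,x))\big)dt,\qquad s:=t-\tau(x).
$$
Then $|\tau-\sigma|+|\nabla\tau|\le C$. The profiles $U,W^*$ are always evaluated at $s$, and we set $v:=u-U$, $w:=W-W^*$. For every $x$,
\begin{equation}\label{phase}
\int_\R\big(\Sigma(u)-\Sigma(U)\big)\,dt=0,
\end{equation}
and the integrand is supported in an interval $|s|\le s_0$ with $s_0\le C$. We enlarge $s_0$ when needed. In particular $v(\cdot,x)$ vanishes somewhere in this interval.

By parabolic estimates, if $\varphi$ is $u$, $W$ or one of their first order derivatives, then $\varphi$, $\nabla\varphi$, $\nabla^2\varphi$, $\partial_t\varphi$ are $O(\min(1,e^{bs}))$. Also $1-u$, $\nabla u$, $\nabla^2u$, $\partial_tu$ are $O(e^{-s/K})$. Since $2b>c^2$, all the norms below are finite and the integrations by parts have no boundary terms. The strong maximum principle gives $0<u<1$. Lemma \ref{lem:W}, with the initial time sent to $-\infty$, gives $|\partial_tW|\le C\ep$. Together with $|W|\le Ce^{bs}$, this yields
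\begin{equation}\label{Wsmall}
|W|\le o(1)\quad\text{for }s\le s_0.
\end{equation}

Let $\nabla_e:=\nabla+\frac ec\partial_t$ and $\Box:=\Delta-c^{-2}\partial_t^2$. The following defects vanish on the planar waves with direction $e$:
$$
h:=\nabla_eu,\qquad k:=\nabla_eW,\qquad q:=\nabla u+p(u)e,\qquad\rho:=\partial_tu-c\,p(u).
$$
The field $q$ is, up to its sign, the shape defect function of \cite{AHR}. From \eqref{p} and \eqref{uE},
\begin{equation}\label{relations}
h=q+\frac ec\rho,\qquad\rho=\nabla\cdot q-p'(u)\,e\cdot q+E,\qquad\Box u=\nabla_e\cdot h-\frac2c\,e\cdot\partial_th.
\end{equation}
The last identity also holds for $(W,k)$ in place of $(u,h)$.

We shall need the function $g$ defined by $g(U(s))=e^{-c^2s}U'(s)$. It satisfies
\begin{equation}\label{g}
g'=-gF/p^2\le0,\qquad|g'(u)|\le Cu^{\alpha/2-1}(1-u)^\kappa.
\end{equation}
Hence $|g(u)-g(U)|\le CU^{\alpha/2-1}|v|$ for all $s$. For $s\ge s_0$ we may also use the exponential decay of $1-u$ and $1-U$. So there is $a_1\in(0,c_1^2/2)$, independent of $L$, such that
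\begin{equation}\label{glip}
|g(u)-g(U)|\le C\big(e^{-c^2s}+e^{-a_1s}\big)|v|.
\end{equation}

Let $\delta>0$ be small compared with $\eta$ and with all our constants. We take
$$
(\lambda,a):=(c^2,\,0.9\,c^2)\ \text{ in case (i)},\qquad(\lambda,a):=(-\delta,\,a_1)\ \text{ in case (ii)},
$$
and define
$$
\mu(x):=\mu_0\exp\big(\lambda(\xi\cdot x-\tau(x))-\delta^2|x|\big),\qquad\omega(s):=e^{-c^2s}+e^{-as}.
$$
In both cases $\lambda(\xi\cdot x-\tau)$ is bounded from above, so we can choose $\mu_0$ such that $\int\mu=1$. From $\int\nabla\mu=0$ we get
\begin{equation}\label{meanslope}
\Big|\int(\nabla\tau-\xi)\,\mu\,dx\Big|\le C\delta.
\end{equation}
Finally we set
$$
\|\varphi\|^2:=\iint|\varphi|^2\omega\mu\,dxdt,\qquad\|\varphi\|_*:=\|\varphi\|+\|\nabla\varphi\|+\|\nabla^2\varphi\|+\|\partial_t\varphi\|,\qquad\mathcal N:=\|h\|_*.
$$

\begin{lem}[Two linear estimates]\label{lem:linear}
(a) If $\|\varphi\|_*<\infty$ and $\partial_t\varphi-D\Delta\varphi+\mathcal V\varphi=\psi$, with $D\in\{1,L\}$ and $0\le\mathcal V\le C$, then $\|\varphi\|_*\le C\|\psi\|$.

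(b) Let $X$ be $L^1(\R)$ or $L^2(\R)$, and let $y\in X$ solve $y'=\ell y+\psi$ with $|\ell|\le C$. Assume that, on each of the half-lines $s\le-s_0$ and $s\ge s_0$, either $\ell\ge\kappa$ or $\ell\le-\kappa$. Then
$$
\|y\|_X\le C\Big(\|\psi\|_X+\min_{|s|\le s_0}|y|\Big).
$$
The last term can be dropped unless the signs of $\ell$ at $(-\infty,+\infty)$ are $(+,-)$.
\end{lem}

\begin{proof}
(a) For $a'\in\{a,c^2\}$ we have $e^{-a's}\mu\asymp\mu_0e^{\beta-a't}$, where $\beta:=\lambda\xi\cdot x+(a'-\lambda)\sigma-\delta^2|x|$. In case (i), $|\nabla\beta|\le1.11\,c$. In case (ii), $|\nabla\beta|\le1.1\,a'/c$. In both cases $|\nabla\beta|^2\le\frac32a'$. Multiplying the equation by $e^{\beta-a't}\varphi$ gives
$$
\iint\Big(\frac{a'}2\varphi^2+D|\nabla\varphi|^2+D\varphi\nabla\beta\cdot\nabla\varphi\Big)e^{\beta-a't}\le\iint\psi\varphi\,e^{\beta-a't}.
$$
The quadratic form is uniformly positive definite, since $\frac32D<2$. Thus $\|\varphi\|\le C\|\psi\|$. We conclude by summing the interior $L^2$ parabolic estimates over unit cylinders, on each of which the weight is comparable to a constant.

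(b) On $[-s_0,s_0]$ we use Gronwall's lemma. On a half-line where the homogeneous solutions decay, we integrate the equation from the finite end and use Young's inequality. On a half-line where they grow, we integrate from infinity, which is allowed since $y\in X$. This also bounds the value at the finite end by $C\|\psi\|_X$.
\end{proof}

\subsection{The reaction zone controls all the defects}

\begin{lem}[Coercivity]\label{lem:coercive}
For small $\ep$,
\begin{equation}\label{size}
\|v\|+\|\partial_tv\|\le C\mathcal N,\qquad\|k\|_*+\|w\|+\|\partial_tw\|+\|E\|\le o(1)\mathcal N.
\end{equation}
Moreover there is $\zeta\in C_c^\infty((\theta,1))$, depending only on $N,f,K$, such that
\begin{equation}\label{coercive}
\mathcal N^2\le C\iint\zeta(u)^2|q|^2\mu\,dxdt.
\end{equation}
\end{lem}

\begin{proof}
Applying $\nabla_e$ to \eqref{uW}, we find
\begin{equation}\label{hk}
\partial_th-\Delta h+f(T)h=(1-u)f'(T)(h+k),\qquad\partial_tk-L\Delta k=(L-1)\Delta h.
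\end{equation}
Lemma \ref{lem:linear} (a) gives $\|k\|_*\le C\ep\mathcal N$. By \eqref{relations}, $\|\Box u\|\le C\mathcal N$ and $\|\Box W\|\le C\ep\mathcal N$. Set $I:=W-Lc^{-2}\partial_tW-(L-1)c^{-2}\partial_tu$, an expression that vanishes on the wave. For fixed $x$, \eqref{uW}, \eqref{p} and \eqref{uE} yield four differential equations in time:
\begin{align}
\partial_t\rho&=c\,(c-p'(u))\rho-c^2(E+\Box u),&\partial_tv&=c\,\frac{p(u)-p(U)}{u-U}\,v+\rho,\label{ode1}\\
\partial_tI&=L\Box W+(L-1)\Box u,&\partial_tw&=\frac{c^2}L(w-I)-\frac{L-1}L\partial_tv.\label{ode2}
\end{align}
We multiply the unknowns by $\omega^{1/2}$, whose logarithmic derivative lies in $[-c^2/2,-a/2]$, and apply Lemma \ref{lem:linear} (b) in $L^2$. By \eqref{p}, the signs for $\rho,v,I,w$ are respectively $(-,+)$, $(+,-)$, $(-,-)$, $(+,+)$. Recall that $v$ has a zero in $|s|\le s_0$. After integration against $\mu$, we obtain
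$$
\|\rho\|+\|\partial_t\rho\|+\|v\|+\|\partial_tv\|\le C(\mathcal N+\|E\|),\qquad\|w\|+\|\partial_tw\|\le C\ep(\mathcal N+\|E\|).
$$
Then \eqref{Ta} gives $\|E\|\le o(1)(\mathcal N+\|E\|)$, and \eqref{size} follows. Since $\nabla\rho=\partial_th-cp'(u)h-\frac ec\partial_t\rho$, we also have $\|\rho\|+\|\nabla\rho\|\le C\mathcal N$.

Next, \eqref{hk} and Lemma \ref{lem:linear} (a) give $\mathcal N\le C_0\|(1-u)f'(T)(h+k)\|$. The factor $(1-u)f'(T)$ is small when $u$ is close to $1$. It is also small when $u$ is below or slightly above $\theta$, by \eqref{Wsmall} and because $f'=0$ on $[0,\theta]$. We can thus choose $\zeta$, with $0\le\zeta\le1$, such that $|(1-u)f'(T)|\le1/(2C_0)$ wherever $\zeta(u)\ne1$, for all small $\ep$. Hence
\begin{equation}\label{local}
\mathcal N\le C\|\zeta(u)h\|\le C\|\zeta(u)q\|+C\|\zeta(u)\rho\|.
\end{equation}
On the support of $\zeta(u)$, $s$ is bounded and $\omega\asymp1$. We multiply the second identity in \eqref{relations} by $\zeta(u)^2\rho\mu$ and integrate by parts. As $|\nabla\mu|\le C\mu$, we get
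$$
\|\zeta(u)\rho\|^2\le C\|\zeta(u)q\|\,(\|\rho\|+\|\nabla\rho\|)+C\|\rho\|\,\|E\|\le C\mathcal N\|\zeta(u)q\|+o(1)\mathcal N^2.
$$
With \eqref{local}, this proves \eqref{coercive}.
\end{proof}

\subsection{The mean error is quadratic}

\begin{lem}[Cancellation]\label{lem:mean}
Let $\mathcal Q:=\mathcal N^2+\eta$ and $\Lambda:=\iint e^{-c^2s}U'(s)\,E\,\mu\,dxdt$. Then $|\Lambda|\le o(1)\mathcal Q$.
\end{lem}

\begin{proof}
We average along the front, setting $\langle\varphi\rangle(s):=\int\varphi(\tau(x)+s,x)\mu(x)\,dx$. Let $n:=\nabla\ln\mu$ and $j:=\nabla\tau-e/c$. An integration by parts gives
\begin{equation}\label{ibp}
\langle\partial_t\varphi\rangle=\langle\varphi\rangle',\qquad\langle\nabla_e\varphi\rangle=-\langle n\varphi\rangle-\langle j\varphi\rangle'.
\end{equation}
We have $j=-\int\Sigma'(u)h\,dt$ and $|n|\le C(|j|+\eta)$. With \eqref{meanslope}, this gives
$$
\|j\|_{L^2(\mu)}+\|n\|_{L^2(\mu)}\le C(\mathcal N+\eta),\qquad\int n\mu=0,\qquad\Big|\int j\mu\Big|\le C\eta.
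$$
Note that $(\mathcal N+\eta)\mathcal N\le C\mathcal Q$. From \eqref{ibp} and \eqref{relations},
$$
\langle h\rangle=-\langle nv\rangle-\langle j\,\partial_tv\rangle-U'\!\int j\mu,\qquad\langle\Box u\rangle=-\langle n\cdot h\rangle-\Big(\langle j\cdot h\rangle+\frac2c\,e\cdot\langle h\rangle\Big)'.
$$
The same formulas hold with $(W,k,w,W^*)$ in place of $(u,h,v,U)$, and $\|(W^*)'\|_{L^2(\omega)}\le o(1)$. By the Cauchy--Schwarz inequality in $x$ and \eqref{size}, we conclude that
\begin{equation}\label{AB}
\langle\Box u\rangle=A_0+A_1',\quad\langle\Box W\rangle=B_0+B_1',\qquad\|A_i\|_{L^2(\omega)}\le C\mathcal Q,\quad\|B_i\|_{L^2(\omega)}\le o(1)\mathcal Q.
\end{equation}

We now estimate $\langle v\rangle$ and $\langle w\rangle$ in the norm
$$
|\varphi|_1:=\int_\R|\varphi|\,\omega_1\,ds,\qquad\omega_1(s):=\min(e^{\kappa_0s},e^{-as}).
$$
Observe that $|\varphi|_1\le C\|\varphi\|_{L^2(\omega)}$ and $\omega_1/U\le C\omega$. Averaging the first equation in \eqref{ode2} gives
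$$
\big(\langle I\rangle-LB_1-(L-1)A_1\big)'=LB_0+(L-1)A_0,
$$
so that $\|\langle I\rangle\|_{L^2(\omega)}\le o(1)\mathcal Q$ by Lemma \ref{lem:linear} (b). We then average the second equation in \eqref{ode2}, and apply the same lemma in $L^1$ to $\omega_1\langle w\rangle$. The signs are $(+,+)$ because $a\le0.9\,c^2$. Therefore
\begin{equation}\label{meanw}
|\langle w\rangle|_1\le o(1)\mathcal Q+C\ep|\langle v\rangle'|_1.
\end{equation}

Next, $\partial_tv-c^{-2}\partial_t^2v=(1-u)f(T)-F(U)+\Box u$. By \eqref{Tc}, \eqref{size} and \eqref{AB},
$$
\langle v\rangle'-c^{-2}\langle v\rangle''-F'(U)\langle v\rangle=\psi+A_1',\qquad|\psi|_1\le C\mathcal Q+o(1)|\langle v\rangle|_1+C|\langle w\rangle|_1.
$$
Since $F=p(c-p')$, this equation factorizes into
$$
\langle v\rangle'=c\,p'(U)\langle v\rangle+z-c^2A_1,\qquad z'=c\,(c-p'(U))(z-c^2A_1)-c^2\psi,
$$
where the first equation defines $z$. The signs for $\omega_1z$ are $(+,+)$, and those for $\omega_1\langle v\rangle$ are $(+,-)$. Expanding \eqref{phase} to second order and averaging, we get $|\int\Sigma'(U)\langle v\rangle\,ds|\le C\mathcal N^2$, hence $\min_{|s|\le s_0}|\langle v\rangle|\le C\mathcal N^2$. Lemma \ref{lem:linear} (b) thus yields
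$$
|\langle v\rangle|_1+|\langle v\rangle'|_1\le C\mathcal Q+o(1)|\langle v\rangle|_1+C|\langle w\rangle|_1.
$$
Combined with \eqref{meanw}, this gives $|\langle v\rangle|_1\le C\mathcal Q$ and $|\langle w\rangle|_1\le o(1)\mathcal Q$.

Finally $e^{-c^2s}U'e^{-\kappa_0|s|}\le C\omega_1$, so \eqref{Tb} and \eqref{size} imply
\[
|\Lambda|\le o(1)|\langle v\rangle|_1+C|\langle w\rangle|_1+o(1)\|v\|^2+C\|w\|(\|v\|+\|w\|)\le o(1)\mathcal Q.\qedhere
\]
\end{proof}

\subsection{Upper and lower bounds on the speed}

\noindent{\bf Proof of Theorem \ref{th:liouville} (i).} We use a space-time form of the weighted energy identity of \cite{FM,GR}. Write $[\varphi]:=\iint\varphi\,e^{-c^2s}\mu$. The weight equals $\mu_0e^{\beta-c^2t}$, with $\beta=c^2\xi\cdot x-\delta^2|x|$, and $[\partial_t\varphi]=c^2[\varphi]$. We multiply \eqref{uE} by $2\partial_tu$ and use $2F(u)\partial_tu=2cp(u)\partial_tu-\partial_t\big(p(u)^2\big)$. This gives
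$$
2[E\,\partial_tu]=[\rho^2]+\big[X+2\partial_tu\,\nabla\beta\cdot\nabla u\big],\qquad X:=(\partial_tu)^2+c^2|\nabla u|^2.
$$
We have $|\nabla\beta-c(1-c\eta)e|\le\delta^2$, $0<c\eta\le1$ and $c^2|h|^2\le2X$. Hence
$$
X+2\partial_tu\,\nabla\beta\cdot\nabla u\ge(1-c\eta)c^2|h|^2+\Big(c\eta-\frac{\delta^2}c\Big)X\ge\frac{c^2}4|h|^2+\frac{c\eta}4X.
$$
Moreover $[X]\ge\kappa$, because $\int\Sigma'(u)\partial_tu\,dt=1$ for every $x$. Since $q=h-e\rho/c$, \eqref{coercive} now gives $[E\,\partial_tu]\ge\kappa\mathcal Q$. On the other hand $\partial_tu=U'+\partial_tv$, so that
$$
[E\,\partial_tu]\le|\Lambda|+\|E\|\,\|\partial_tv\|\le o(1)\mathcal Q
$$
by \eqref{size} and Lemma \ref{lem:mean}. As $\mathcal Q\ge\eta>0$, this is a contradiction for small $\ep$. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{th:liouville} (ii).} Here we estimate a burning rate from below, as in \cite{CKOR}. The multiplier is $g(u)$, the optimal test function in the variational principle of Benguria and Depassier \cite{BD}. Let $G(u):=\int_0^ug$ and $H(u):=2\int_0^u|g'|p$. By \eqref{uE} and \eqref{g},
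\begin{equation}\label{entropy}
\partial_tG(u)+e\cdot\nabla H(u)-\nabla\cdot\big(g(u)\nabla u\big)=|g'(u)|\,|q|^2+g(u)E.
\end{equation}
All terms decay exponentially in $|s|$. The singularity of $g'$ at $0$ is harmless, since $u\ge0$ implies $|\nabla u|^2\le Cu\sup_{B_1(x)}(u+|\nabla^2u|)$. Integrating \eqref{entropy} in time for the planar wave shows that $H(1)=cG(1)\ge\kappa$.

We integrate \eqref{entropy} against $\mu\,dxdt$, noting that now $|\nabla\mu|\le C\delta\mu$. The first term gives $H(1)/c$, and the third is $O(\delta)$. For the second, we have $\int\nabla H(u)\,dt=-H(1)\nabla\tau_H$, where $\tau_H:=\int(\mathbf 1_{t>0}-H(u)/H(1))\,dt$. As $|\tau_H-\tau|\le C$, an integration by parts and \eqref{meanslope} give $\int\mu\nabla\tau_H=\xi+O(\delta)$. Therefore
$$
H(1)\eta+\iint|g'(u)|\,|q|^2\mu=-\iint g(u)E\,\mu+O(\delta).
$$
On the support of $\zeta$ we have $F\ge\kappa$ for small $\ep$, hence $|g'|\ge\kappa$. Using \eqref{coercive}, the smallness of $\delta/\eta$, and then \eqref{glip}, we arrive at
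$$
\kappa\mathcal Q\le\Big|\iint g(u)E\,\mu\Big|\le|\Lambda|+C\|v\|\,\|E\|\le o(1)\mathcal Q.
$$
This is again a contradiction for small $\ep$. \qed

\section{Bounded width for the Cauchy problem}\label{s:width}

We return to the data of Assumption \ref{ass:data}. Constants may now depend on $N,f,\vartheta,r,M,\gamma$, but not on $L$, on $\Omega$ or otherwise on the data.

\begin{prop}[Bounded width]\label{prop:width}
There is $K\ge2$ such that the following holds for small $\ep$. The solution is global and $T\le M+2$. There is a function $\sigma\ge0$, with Lipschitz constant at most $1/(0.99\,c_1)$, such that $\sigma\le K$ on $\Omega$ and, for $t\ge2$,
\begin{equation}\label{width}
T+u\le K\big(e^{b(t-\sigma)}+t^{-\gamma}\big),\qquad Y+|\Delta Y|\le Ke^{-(t-\sigma)/K},\qquad f(T)\ge\tfrac1K\ \text{ if }t\ge\sigma+K.
\end{equation}
\end{prop}

The idea, in the spirit of \cite{Zla}, is to compare two speeds. A point where the fuel is almost exhausted launches a flame with speed almost $c_1$, whereas away from such points heat travels strictly more slowly. We only need $W$ to be small near the front, and this follows from its slow variation.

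We modify $f$ on $(M+3,\infty)$ so that it stays positive and is constant near infinity. This is harmless, as we shall prove that $T\le M+2$. The solution is then global, $0\le W_0\le M$, and Lemma \ref{lem:W} applies. From $f(T)\le CT$, $u(0)\le T_0$ and the Lipschitz continuity of $d$, we get
\begin{equation}\label{crude}
(T+u)(t,x)\le M(t)(1+d(x))^{-\gamma},
\end{equation}
where $M(t)$ is nondecreasing and independent of $L$. We also note that
\begin{equation}\label{Teq}
\partial_tT-L\Delta T=F_1(T)+Wf(T).
\end{equation}
Let $\vartheta_0:=(1+\theta)/2$, so that $f\ge\kappa$ on $[\vartheta_0,\infty)$.

\subsection{Spreading from a hot point}

\begin{lem}[Ignition]\label{lem:ignition}
Let $(\vartheta',r')$ be igniting, $0<\nu<c_1$ and $u^\sharp<1$. For any large enough $S$ there is $\iota>0$ with the following property. If $\ep\le\iota$, $T(t,\cdot)\ge\vartheta'$ on $B_{r'}(x)$, and $W(t',y)\ge-\iota(1+|y-x|)$ on $[t,t+3S]\times\R^N$, then $u\ge u^\sharp$ on $[t+S,t+3S]\times\overline B_{\nu S}(x)$.
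\end{lem}

\begin{proof}
We may take $(t,x)=(0,0)$. Let $V_L$ solve \eqref{scalar} with diffusivity $L$ and datum $\vartheta'\mathbf 1_{B_{r'}}$. By \eqref{Teq} and the Lipschitz continuity of $F_1$, we have $T\ge V_L-C_S\,\iota\sqrt{1+|y|^2}$ up to time $3S$. Also $V_L\to V_1$ uniformly on $[1,3S]\times\R^N$ as $L\to1$. By \eqref{AW}, for large $S$ and then small $\iota$, we get $T\ge\vartheta_0$ on $[S-\sqrt S,3S]\times B_{\nu S+\sqrt S}$. There $\partial_tY\le\Delta Y-\kappa Y$. Hence $Y\le Ce^{-\kappa\sqrt S}$ on the smaller cylinder of the statement.
\end{proof}

Let $r_0$ be such that $(\vartheta_0,r_0)$ is igniting. The Harnack inequality for the linear equation satisfied by $Y$ provides $u^\sharp\in(\vartheta_0,1)$ such that $u(t,x)\ge u^\sharp$, $t\ge2$, implies $u(t-1,\cdot)\ge(1+\vartheta_0)/2$ on $B_{r_0}(x)$.

The branch issuing from $O$ in the proof of Proposition \ref{prop:wave} depends continuously on the speed. So there are $\nu_1\in(0.99\,c_1,c_1)$ and a function $\Psi$ on $[0,\infty)$, convex near infinity, such that
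$$
\Psi''+\nu_1\Psi'+F_1(\Psi)=0,\qquad\Psi(0)=\frac{1+u^\sharp}2,\qquad\Psi(z)\asymp-\Psi'(z)\asymp e^{-\nu_1z}.
$$
We fix $\nu_1<\nu_2<\nu_3<c_1$. Lemma \ref{lem:ignition}, applied from time $t-1$, provides $S\ge1$ and $\iota_1\in(0,u^\sharp-\vartheta_0)$ with the following property. If $\ep\le\iota_1$, $t\ge2$ and $|\nabla W|+|\partial_tW|\le\iota_1$ from time $t-1$ on, then
\begin{equation}\label{spread}
u(t,x)\ge u^\sharp\ \text{ and }\ W(t,x)\ge-\iota_1\quad\Longrightarrow\quad u\ge u^\sharp\ \text{ on }[t+S,t+2S]\times\overline B_{\nu_2S}(x).
\end{equation}

We shall choose, in this order, $\ell$ large, $\iota\le\iota_1$ small, $t_0\ge3$ large, $t_1\ge t_0+3\ell/\nu_2$ large, and finally $\ep$ small. By Lemma \ref{lem:W} we can ensure that
\begin{equation}\label{Wbounds}
|\nabla W|+|\partial_tW|\le\iota\ \text{ for }t\ge t_0-1,\qquad-\iota_1\le W\le M+\iota_1\ \text{ for }t\le t_1+S.
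\end{equation}
We say that $(t,y)$ is \emph{hot} if $t\ge t_0$ and $u(t,y)\ge u^\sharp$. By Lemma \ref{lem:W} and Lemma \ref{lem:ignition}, applied at time $0$ around each point of $\Omega$, the point $(t_1,y)$ is hot whenever $d(y)\le\nu_3t_1$. We define
$$
\sigma(x):=\min\Big\{t+\frac{|x-y|}{\nu_2}:\ (t,y)\text{ is hot}\Big\}.
$$
This function is $1/\nu_2$-Lipschitz, and $t_0\le\sigma\le t_1+(d-\nu_3t_1)_+/\nu_2$. Thus
\begin{equation}\label{far}
\sigma(x)>t_1\quad\Longrightarrow\quad d(x)\ge\nu_2\sigma(x)+R,\qquad R:=(\nu_3-\nu_2)t_1.
\end{equation}

\subsection{Estimates on both sides of the front}

\noindent{\bf Ahead of the front.} Let $\sigma(x)>t_1$, and take $x=0$ to simplify the notation. Let $\varrho$ be smooth, with $|y|\le\varrho(y)\le\max(|y|,\ell)$, $|\nabla\varrho|\le1$ and $|\Delta\varrho|\le C/\ell$. We set
$$
z(t,y):=\nu_2(\sigma(0)-t)-\varrho(y),\qquad Q:=\{(t,y):\ t_0\le t\le\sigma(0)-3\ell/\nu_2,\ z\ge0\}.
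$$
By the definition of $\sigma$, $u\le u^\sharp$ in $Q$. Our barrier is
$$
\overline T:=\Psi(z)+\chi,\qquad\chi:=M(t_0)X^{-\gamma},\qquad X:=z+R+\frac{\nu_2t}2.
$$
The term $\chi$ is a traveling power of the kind used in \cite{Alf}, and takes care of the initial tail. At time $t_0$ we have $d\ge X$ by \eqref{far}, so that $T+u\le\chi$ by \eqref{crude}.

At points of $Q$ where $|\nabla\varrho|<1$ we have $z\ge2\ell$, hence $\Psi''(z)\ge0$. Since $\nu_2>\nu_1$, it follows that, for $\ell,R$ large and $\ep$ small,
\begin{equation}\label{barrier}
\partial_t\overline T-D\Delta\overline T\ge F_1(\Psi)+\kappa\Psi+\kappa\chi/X\quad\text{in }Q,\qquad D\in\{1,L\}.
\end{equation}
Here and up to \eqref{cone}, $\kappa$ and $C$ do not depend on $\ell,\iota,t_0,t_1$. As $\gamma(m-1)>1$, both $\chi$ and $X\chi^{m-1}$ tend to $0$ uniformly as $R\to\infty$.

Suppose that $T$ touches $\overline T$ for the first time at $(t,y)\in Q$. There is $y'$ with $|y'-y|\le\ell$ and $z(t,y')\ge\ell$. Since $W\le T\le\overline T$ at $(t,y')$, \eqref{Wbounds} gives
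$$
W(t,y)\le\iota':=\Psi(\ell)+\sup_Q\chi+\iota\ell,
$$
which is as small as we wish. Then $T(t,y)\le u^\sharp+\iota'<\Psi(0)$, so the point is not on the lateral boundary $\{z=0\}$. At this point, \eqref{Teq} and the inequality $(\Psi+\chi)^{m-1}\chi\le C(\chi^\alpha\Psi+\chi^m)$ give
$$
\partial_tT-L\Delta T\le F_1(\Psi)+C(\chi^\alpha+\iota')\Psi+C\chi^m.
$$
This is strictly less than the right side of \eqref{barrier}, a contradiction. Hence $T\le\overline T$ in $Q$. Then $\partial_tu-\Delta u\le C(\Psi+\chi^m)$ in $Q$, and $u\le\overline T$ on its parabolic boundary. By \eqref{barrier} again,
\begin{equation}\label{cone}
T+u\le C\,\overline T\quad\text{in }Q.
\end{equation}
We evaluate this at $y=0$, where $z\ge\nu_2(\sigma(0)-t)-\ell\ge2\ell$. For $\ell$ and $R$ large, we find $|W(t,x)|\le\iota_1/2$ for $t_0\le t\le\sigma(x)-3\ell/\nu_2$. For small $\iota$, \eqref{Wbounds} then gives $|W(t,x)|\le\iota_1$ up to time $\sigma(x)+S$. If instead $\sigma(x)\le t_1$, we use the second part of \eqref{Wbounds}. In all cases,
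\begin{equation}\label{layer}
-\iota_1\le W(t,x)\le M+\iota_1\qquad\text{for }t\le\sigma(x)+S.
\end{equation}

\medskip

\noindent{\bf Behind the front.} Let $x\in\R^N$, and let $(t',y)$ be a hot point achieving the minimum that defines $\sigma(x)$. On the segment $[y,x]$, $\sigma$ increases from $t'$ with slope $1/\nu_2$. Let $y_i$ be the points of this segment with $|y_i-y|=i\nu_2S$. By \eqref{spread}, \eqref{layer} and induction, all the points $(\sigma(y_i),y_i)$ are hot. Applying \eqref{spread} to the last one gives $u(\sigma(x)+S,x)\ge u^\sharp$.

By \eqref{layer}, $T\ge\vartheta_0$ on the boundary of $\mathcal B:=\{t>\sigma(x)+S\}$. Since $\partial_tT\ge L\Delta T$, the same holds in $\mathcal B$, where therefore $f(T)\ge\kappa$. Let $\tilde\sigma$ be a mollification of $\sigma$ with $|\tilde\sigma-\sigma|\le C$ and $|\Delta\tilde\sigma|\le1/4$. For all small $\beta>0$, the function $\varphi_\beta:=e^{-\beta(t-\tilde\sigma)}$ satisfies
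$$
-2\beta\varphi_\beta\le\partial_t\varphi_\beta-D\Delta\varphi_\beta\le-\tfrac\beta2\varphi_\beta,\qquad D\in\{1,L\}.
$$
The maximum principle gives $Y\le C\varphi_\beta$ in $\mathcal B$ for some such $\beta$, and this is trivial outside $\mathcal B$. Interpolating with the $C^{2,1/2}$ bound of Lemma \ref{lem:W}, we get $|\Delta Y|\le C\varphi_{\beta/5}$ for $t\ge2$. By \eqref{uW}, $W+C\ep\varphi_{\beta/5}$ is then a subsolution of $\partial_t-L\Delta$ in $\mathcal B$. With \eqref{layer}, this gives $W\le M+\iota_1+C\ep$ everywhere, hence $T\le M+2$.

The first bound in \eqref{width} follows from \eqref{cone} and $\nu_1\nu_2\ge b$ when $\sigma(x)>t_1$ and $t_0\le t\le\sigma(x)-3\ell/\nu_2$. In the remaining cases it follows from $T\le M+2$, by enlarging $K$. Proposition \ref{prop:width} is proved. \qed

\section{Huygens' principle}\label{s:huygens}

We now prove Theorem \ref{th:main}. The constant $K$ of Proposition \ref{prop:width}, which we may take larger than $M+2$, does not depend on $L$. We choose $\ep_0\le\ep_K$ such that this proposition applies, and we fix $L$ with $|L-1|\le\ep_0$. We claim that, uniformly with respect to the data,
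\begin{equation}\label{claim}
c\,\sigma(x)/d(x)\to1\quad\text{as }d(x)\to\infty.
\end{equation}

Consider a sequence of solutions, with associated $\Omega_n,d_n,\sigma_n$, and points $y_n$ such that $\sigma_n(y_n)\to\infty$. By \eqref{width} and parabolic estimates, the solutions centered at $(\sigma_n(y_n),y_n)$ converge, along a subsequence, to a $K$-flame. Its arrival time is $\sigma_\infty=\lim\big(\sigma_n(y_n+\cdot)-\sigma_n(y_n)\big)$. Note also that $d_n(y_n)\to\infty$ implies $\sigma_n(y_n)\to\infty$, by \eqref{crude} and the bound on $Y$ in \eqref{width}. In what follows, $\eta\in(0,1)$ and $\ell_n:=d_n(x_n)\to\infty$.

\medskip

\noindent{\bf The flame is not faster than $c_L$.} Suppose that $c\,\sigma_n(x_n)\le(1-\eta)\ell_n$. Let $y_n$ minimize
$$
x\mapsto\sigma_n(x)+\frac{1-\eta/2}c\sqrt{|x-x_n|^2+\ell_n}.
$$
Comparing with the value at $x_n$ and using $\sigma_n\ge0$, we get $\limsup|y_n-x_n|/\ell_n<1$. Hence $d_n(y_n)\to\infty$. The Hessian of the second term tends to $0$ uniformly. So the limit flame satisfies $\sigma_\infty(x)\ge\xi\cdot x$ for some $\xi$ with $|\xi|\le(1-\eta/2)/c$. This contradicts Theorem \ref{th:liouville} (i).

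\medskip

\noindent{\bf The flame is not slower than $c_L$.} Suppose that $c\,\sigma_n(x_n)\ge(1+\eta)\ell_n$. Take $z_n\in\Omega_n$ with $|x_n-z_n|=\ell_n$, and let $y_n$ maximize $\sigma_n-\psi_n$, where
$$
\psi_n(x):=\frac{1+\eta/2}c\,|x-z_n|+\frac\eta{4c\ell_n}|x-z_n|^2.
$$
The maximum is at least $\eta\ell_n/(4c)$. Hence $\sigma_n(y_n)\to\infty$ and, since $\sigma_n(z_n)\le K$, $|y_n-z_n|\to\infty$. The Hessian of $\psi_n$ thus tends to $0$ on balls of fixed radius around $y_n$. Moreover $|\nabla\psi_n(y_n)|$ lies between $(1+\eta/2)/c$ and the Lipschitz constant of $\sigma_n$. So the limit flame satisfies $\sigma_\infty(x)\le\xi\cdot x$ with $|\xi|>1/c$. This contradicts Theorem \ref{th:liouville} (ii), and \eqref{claim} is proved.

\medskip

\noindent{\bf Conclusion.} The limit \eqref{ahead}, and the part of \eqref{behind} concerning $Y$, follow from \eqref{width}, \eqref{claim} and $\sigma\le K+Cd$. By \eqref{Z},
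$$
T-e^{Lt\Delta}(T_0+Y_0)=(L-1)Z-Y.
$$
It thus remains to prove that $Z(t,x)\to0$ uniformly in $\{\sigma(x)\le(1-\eta')t\}$, for any $\eta'>0$. On the ball $B$ with center $x$ and radius $t^{2/3}$ we have $\sigma=\sigma(x)+O(t^{2/3})$. We split the integral in \eqref{Z} at $t'=\sigma(x)+t^{3/4}$.

Before this time, $t-t'\ge\eta't/2$ for large $t$, and the integrand is $O\big(t^{-1}(\sup_Bu(t',\cdot)+e^{-\kappa t^{1/3}})\big)$. By \eqref{width}, $\sup_Bu(t',\cdot)\to0$ uniformly, except when $t'\le t^{3/4}$ or $|t'-\sigma(x)|\le t^{3/4}$. This part of the integral therefore tends to $0$. After this time, $\Delta u(t',\cdot)$ is bounded, and it is $O(e^{-\kappa t^{3/4}})$ on $B$. As the heat kernel has mass $O(e^{-\kappa t^{1/3}})$ outside $B$, this part also tends to $0$. The proof of Theorem \ref{th:main} is complete. \qed

\end{document}
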